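\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathsf e}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\title{\bf Pointwise Strong Solutions and Sharp Second Order Regularity for Stochastic Porous Media Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Stochastic porous media equations on the torus, with nonlinear multiplicative noise vanishing at $u=0$, are shown to have solutions that are strong in the sense of the deterministic theory. The function $|u|^{m-1}u$ has integrable second derivatives, and $u(\cdot,x)$ is an It\^o process for almost every $x$. This holds for all $m>1$ and in every dimension. For sign-changing data of bounded variation we prove a stochastic B\'enilan--Crandall estimate and $W^{2,1}$ regularity. For bounded nonnegative data we prove $u^m\in L^q_tW^{2,q}_x$ at positive times. For Lipschitz noise and $1<q\le2$ this holds whenever $(m-2)q<m-1$, and that range is sharp.
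\end{abstract}

\noindent{\bf Mathematics Subject Classification}: Primary: 60H15, 35B65. Secondary: 35K65, 76S05.

\section{Introduction}

We study the stochastic porous media equation (SPME)
\begin{equation}\label{spme}
 du=\Delta u^{[m]}\,dt+\sigma(x,u)\,dW,\qquad u^{[m]}:=|u|^{m-1}u,\quad m>1,
\end{equation}
and prove that it can be solved pointwise. The second derivatives of $u^{[m]}$ are integrable functions, and \eqref{spme} holds as an identity between real-valued processes for almost every $x$.

Our starting point is the theorem of Gess \cite{G12} that SPDE of gradient type have analytically strong solutions. There, strong means that the drift is square integrable in the Hilbert space in which the equation is a gradient flow. For \eqref{spme} this space is $H^{-1}$, so the theorem provides one derivative, $u^{[m]}\in L^2_tH^1_x$. In the deterministic theory such solutions are called weak energy solutions. The word strong is reserved for solutions whose terms $\partial_tu$ and $\Delta u^{[m]}$ are functions \cite{V07}. That deterministic solutions are strong in this sense is a basic result, due to Aronson, B\'enilan, Crandall and Gariepy \cite{AB79,BC81,B83,BG95}. Its proofs rest on the invariance of the equation under translations and dilations of time, which noise destroys.

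Let us recall what is known for \eqref{spme}. It is well posed in the variational sense for noise that is Lipschitz in $H^{-1}$ \cite{BDR16}, and in the kinetic or entropy sense for nonlinear noise \cite{GH18,DGG19}. The bound $u^{[(m+1)/2]}\in L^2_tH^1_x$ was proved in \cite{K06,RW08} and strengthened in \cite{G12}. Velocity averaging gives $u\in L^m_tW^{s,m}_x$ for $s<2/m$, by \cite{G21} without noise and by \cite{BGW22} with multiplicative noise. Without noise it also gives $u^{[m]}\in L^1_tW^{s,1}_x$ for $s<2$ \cite{GST20}. All these estimates stop short of two derivatives. To our knowledge, it was open whether $\Delta u^{[m]}$ is even a measure, except for spatially constant linear noise, which a time change removes.

We obtain two results. Theorem \ref{thm:signed} treats sign-changing solutions and gives $u^{[m]}\in L^1_tW^{2,1}_x$ at positive times, together with the B\'enilan--Crandall rate $1/t$. Theorem \ref{thm:positive} treats nonnegative solutions and allows noise such as $u^\gamma dW$ with $\gamma>\frac12$. For Lipschitz noise it gives
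\[
 u^m\in L^2_tH^2_x\quad\text{if }m<3,\qquad\quad
 u^m\in L^q_tW^{2,q}_x\ \text{ for }q<\frac{m-1}{m-2}\quad\text{if }m\ge3 .
\]
Both thresholds are sharp in every dimension. For comparison, the classical deterministic result of B\'enilan \cite{B83} is $\Delta u^m\in L^q_{loc}$ for $q<1+\frac1m$. We know of no earlier proof, even for $\sigma=0$, of the $W^{2,1}$ bound for sign-changing solutions or of the sharp range in dimension $d\ge2$. The noise has to vanish at $u=0$. Additive noise and boundary value problems are not covered.

The proofs go as follows. Write $v=u^{[m]}$, $a=m|u|^{m-1}$ and $w=\Delta v$. Without noise, $z=tw+u/(m-1)$ solves the linearized equation $\partial_tz=\Delta(az)$, which contracts $L^1$. This is the B\'enilan--Crandall argument. With noise, the martingale part of $z$ does not vanish where $z$ does, and It\^o's formula for $|z|$ produces a local time. We therefore estimate the Euclidean length of the vector
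\[
 Z=(z,\ \nabla u,\ \sqrt t\,u),
\]
whose components all solve the linearized equation up to errors. The It\^o correction is now divided by $|Z|\ge|\nabla u|$, and its worst part is $t^2a^2|\nabla u|^3$. This cubic term is controlled by the dissipation of the $L^1$ norm of $(\nabla u,\sqrt t\,u)$, which measures the curvature of level sets. The same dissipation controls the full Hessian in terms of the Laplacian. The argument needs exact homogeneity, so we regularize in a time-dependent way that preserves the scaling symmetry.

For nonnegative solutions we freeze the diffusion coefficient on a thin range of \emph{values} of $u$. Maximal regularity for the heat equation then bounds $D^2v$ on $\{u\approx\delta\}$ by $|\nabla v|^2/v$, with no continuity of $u$ required. Interpolating between an entropy estimate and a second order energy estimate, and summing over $\delta$, gives the sharp exponent.

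Several tools are borrowed. Localizing in the values of $u$ is the idea behind velocity averaging \cite{TT07,G21}. The integrations by parts in Lemma \ref{lem:weighted} are of the kind systematized in \cite{JM06} and used for the pressure in \cite{DP21}. The decomposition in Lemma \ref{lem:hessian} is a variant of that in \cite{SZ98}. Subtracting a stochastic convolution is as in \cite{DMH15}, and the passage from measures to functions follows the plan of \cite{BG95}.

Section \ref{sec:main} states the results. Section \ref{sec:approx} constructs approximations and proves uniqueness. The two theorems are proved in Sections \ref{sec:signed} and \ref{sec:positive}. Section \ref{sec:appl} contains applications and the proof of sharpness.

\section{Setup and Main Results}\label{sec:main}

Let $d\ge1$, $m>1$, $\T=\R^d/\mathbb Z^d$ and $Q=(0,T)\times\T$. Let $W=(\beta^k)_{k\ge1}$ be a cylindrical Wiener process on $\ell^2$ with respect to a normal filtration, and write $\sigma\,dW=\sum_k\sigma^kd\beta^k$. Euclidean, $\ell^2$ and Hilbert--Schmidt norms are denoted by $|\cdot|$, and $\|\cdot\|_p$ is the norm of $L^p(\T)$. Integrals without a domain are over $\T$. The initial condition $u_0\in L^\infty(\T)$ is deterministic. We always assume:

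\begin{enumerate}
\item[(A1)] $\sigma:\T\times\R\to\ell^2$ is continuous, is $C^1$ on $\{r\ne0\}$, and $|\sigma(x,r)|\le C(1+|r|)$. There is $\gamma\in(\frac12,1]$ such that, for each $R$,
\[
 |\sigma|+|\nabla_x\sigma|+|r||\partial_r\sigma|\le C_R|r|^\gamma\qquad\text{for }0<|r|\le R.
\]
\end{enumerate}
For sign-changing solutions we need more smoothness.
\begin{enumerate}
\item[(A2)] $\sigma(x,r)=r\,g(x,r)$ with $g\in C^2(\T\times\R;\ell^2)$.
\end{enumerate}
The next condition is used only to state moment estimates. The almost sure statements do not require it.
\begin{enumerate}
\item[(A3)] For some $M\ge1$ we have $|u_0|\le M$, and $\sigma(x,r)=0$ for $|r|\ge M$.
\end{enumerate}

\begin{definition}\label{def}
A progressively measurable random field $u$ is a pointwise strong solution of \eqref{spme} on $(0,T]$ with initial condition $u_0$ if:
\begin{enumerate}
\item[(i)] $u\in L^\infty(Q)$ a.s., and $\|u(t)-u_0\|_1\to0$ in probability as $t\to0$;
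\item[(ii)] $u^{[m]}\in L^1(t_0,T;W^{2,1}(\T))$ a.s., for every $t_0>0$;
\item[(iii)] for almost every $x$, almost surely, for all $0<t_0\le t\le T$,
\begin{equation}\label{pointwise}
 u(t,x)=u(t_0,x)+\int_{t_0}^t\Delta u^{[m]}(t',x)\,dt'+\int_{t_0}^t\sigma(x,u(t',x))\,dW_{t'}.
\end{equation}
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:signed}
Assume (A1), (A2) and $u_0\in L^\infty\cap BV$. Then \eqref{spme} has a unique pointwise strong solution on $(0,T]$. If (A3) holds, then
\begin{equation}\label{est:signed}
 \operatorname*{ess\,sup}_{0<t<T}\E\Big(t\|\Delta u^{[m]}(t)\|_1+|u(t)|_{BV}\Big)
 +\E\int_0^Tt\|D^2u^{[m]}\|_1dt\le C\big(1+|u_0|_{BV}\big),
\end{equation}
with $C=C(d,m,T,M,\sigma)$.
\end{theorem}

\begin{theorem}\label{thm:positive}
Assume (A1) and $0\le u_0\in L^\infty$. Then \eqref{spme} has a unique pointwise strong solution on $(0,T]$, and $u\ge0$. Let $q\in(1,2]$ satisfy
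\begin{equation}\label{range}
 (m-3)(q-1)<(2\gamma-1)(2-q).
\end{equation}
Then almost surely
\begin{equation}\label{est:positive}
 \int_0^Tt^q\Big(\|D^2u^m\|_q^q+\|\nabla u^{m/2}\|_{2q}^{2q}\Big)dt<\infty .
\end{equation}
If (A3) holds, the expectation of this integral is at most $C(d,m,q,T,M,\sigma)$.
\end{theorem}

Condition \eqref{range} holds for $q$ close to $1$, and it holds for $q=2$ if $m<3$. For $\gamma=1$ it reads $(m-2)q<m-1$. Proposition \ref{prop:sharp} shows that this cannot be improved.

\begin{remark}
The solutions are constructed as $L^1$ limits of classical solutions with uniform moment and energy bounds. They therefore satisfy the entropy inequalities, and coincide with the entropy solutions of \cite{DGG19} under the assumptions of that paper. The proofs below do not use this.
\end{remark}

\section{Approximation and Uniqueness}\label{sec:approx}

We assume (A3) everywhere except in Section \ref{sec:local}, where it is removed, and in Section \ref{sec:appl}. We increase $M$ by one to leave room for mollification. Constants $C$ do not depend on the approximation index $n$.

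\subsection{Classical solutions}

We use equations of the form
\begin{equation}\label{approx}
 du_n=\Delta\phi_n(t,u_n)\,dt+\sigma_n(t,x,u_n)\,dW,\qquad u_n(0)=u_{0,n}.
\end{equation}

\emph{Case I (Theorem \ref{thm:signed}).} Fix a smooth odd function $\Phi$ with $\Phi'>0$ and $\Phi(r)=r^{[m]}$ for $|r|\ge1$. Let $u_{0,n}$ be a mollification of $u_0$, and $g_n$ a mollification of the first $n$ components of $g$. For $t_n\in(0,1]$ set
\begin{equation}\label{reg}
\begin{gathered}
 s=t+t_n,\qquad \eps=\eps(t)=\frac1n\Big(\frac{t_n}s\Big)^{1/(m-1)},\qquad
 \phi_n(t,r)=\eps^m\Phi(r/\eps),\\
 \rho_n=m\phi_n/\partial_r\phi_n,\qquad \sigma_n=\rho_n\,g_n .
\end{gathered}
\end{equation}
Note that $\rho_n=r$ for $|r|\ge\eps$. The function $v_{0,n}=\phi_n(0,u_{0,n})$ does not depend on $t_n$, so we can choose $t_n$ with
\begin{equation}\label{tn}
 t_n\big(\|\Delta v_{0,n}\|_1+\|\nabla v_{0,n}\|_2^2\big)\le1 .
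\end{equation}

\emph{Case II (Theorem \ref{thm:positive}).} Let $\phi_n(r)=r^{[m]}$, and let $u_{0,n}$ be a mollification of $u_0$ plus $1/n$. To obtain $\sigma_n$, keep the first $n$ components of $\sigma$, cut off near $r=0$ at scale $1/n$, and mollify. We arrange that $\sigma_n=0$ for $|r|\le1/n$ and that (A1) holds uniformly in $n$.

In both cases $\sigma_n$ is smooth and vanishes for $|r|\ge M$. Moreover $u_{0,n}\to u_0$ in $L^1$, and
\begin{equation}\label{unif}
 \vartheta_n:=\sup_{t\le T,\ x\in\T,\ |r|\le M}\Big(\big|\sqrt{\partial_r\phi_n}-\sqrt m\,|r|^{\frac{m-1}2}\big|+|\sigma_n-\sigma|\Big)\to0 .
\end{equation}

\begin{lemma}\label{lem:classical}
Equation \eqref{approx} has an adapted solution with paths in $C([0,T];C^k(\T))$ for every $k$, and $|u_n|\le M$. In Case II, $u_n\ge1/n$.
\end{lemma}

\begin{proof}
Let $J=[-M,M]$ in Case I and $J=[1/n,M]$ in Case II. Modify $\phi_n$ for $r\notin J$ so that it is smooth, affine for large $|r|$, and $\partial_r\phi_n$ is bounded below by a positive constant. Let $\Theta_t(x,y)$ solve $d\Theta=\sigma_n(t,x,\Theta)dW$, $\Theta_0=y$. By the theory of stochastic flows \cite[Section 4.6]{Ku90}, $\Theta$ is smooth in $(x,y)$, all these derivatives are H\"older continuous in $t$, and $\partial_y\Theta>0$. Also $\Theta_t(x,y)=y$ for $y$ outside the interior of $J$.

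For fixed $\omega$ consider the equation
\[
 \partial_ty=(\partial_y\Theta_t)^{-1}(x,y)\,\Delta\big[\phi_n\big(t,\Theta_t(x,y(t,x))\big)\big],\qquad y(0)=u_{0,n}.
\]
It has the form $\partial_ty=\partial_r\phi_n(t,\Theta)\Delta y+b(t,x,y,\nabla y)$, where $b$ is a polynomial of degree two in $\nabla y$. By \cite[Theorem V.8.1]{LSU68} it has a unique classical periodic solution. This solution is smooth in $x$ by Schauder estimates, and it is adapted by uniqueness. The endpoints of $J$ are constant solutions, so $y$ takes values in $J$. By the It\^o--Wentzell formula, $u_n=\Theta_t(x,y(t,x))$ solves \eqref{approx}.
\end{proof}

The next lemma is a doubling of variables argument, as in \cite{CG99,DGG19}.

\begin{lemma}\label{lem:conv}
The sequence $u_n$ converges in $C([0,T];L^1(\Omega\times\T))$ to a limit $u$ with $u(0)=u_0$.
\end{lemma}

\begin{proof}
Write $U=u_n(t,x)$ and $\tilde U=u_{n'}(t,y)$. Let $a=\partial_r\phi_n$, $\tilde a=\partial_r\phi_{n'}$ and $\vartheta=\vartheta_n+\vartheta_{n'}$. Let $\varrho_h=\varrho_h(x-y)$ be a mollifier of width $h$. Let $\eta\in C^2$ be even and convex, with $\big|\eta(r)-|r|\big|\le\lambda$ and $\eta''\le C\lambda^{-1}\one_{|r|\le\lambda}$. Apply It\^o's formula to $\iint\eta(U-\tilde U)\varrho_h$.

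Integrating by parts with $\nabla_x\varrho_h=-\nabla_y\varrho_h$, the two diffusion terms give
\[
 -\iint\eta''\big(a|\nabla U|^2+\tilde a|\nabla\tilde U|^2-(a+\tilde a)\nabla U\cdot\nabla\tilde U\big)\varrho_h
 \le\iint\Xi(U,\tilde U)\,\nabla U\cdot\nabla\tilde U\,\varrho_h,
\]
where $\Xi(r,r')=\eta''(r-r')\big(\sqrt{a(r)}-\sqrt{\tilde a(r')}\big)^2$. The last integrand is $\varrho_h\,\nabla_x\cdot\nabla_y\int_{-M}^U\int_{-M}^{\tilde U}\Xi$. Hence the right hand side is at most $Ch^{-2}\iint_{[-M,M]^2}\Xi$. Fix $\ell\in(1,m\wedge2)$. Since
\[
 \int_{-M}^M\big||r+\xi|^{\frac{m-1}2}-|r|^{\frac{m-1}2}\big|^2dr\le C|\xi|^\ell\qquad(|\xi|\le1),
\]
this is at most $Ch^{-2}(\lambda^\ell+\vartheta^2)$.

By (A1), $\sigma$ is Lipschitz in $x$ and $\gamma$-H\"older in $r$. So the It\^o correction is at most $C\lambda^{-1}(\lambda^{2\gamma}+h^2+\vartheta^2)$. Choose $\lambda=h^b$ with $2/\ell<b<2$. We obtain
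\[
 \lim_{h\to0}\ \limsup_{n,n'\to\infty}\ \sup_{t\le T}\E\iint|u_n(t,x)-u_{n'}(t,y)|\varrho_h=0 .
\]
This includes the case $n=n'$. The triangle inequality now shows that $(u_n)$ is a Cauchy sequence.
\end{proof}

As $|u_n|\le M$, the convergence holds in every $L^p$ with $p<\infty$. The stochastic integrals $\int_0^\cdot\sigma_n(t,x,u_n)dW$ then converge to $\int_0^\cdot\sigma(x,u)dW$ in $L^2(\Omega\times\T;C([0,T]))$.

\subsection{Uniqueness and removal of (A3)}\label{sec:local}

\begin{lemma}\label{lem:unique}
Assume (A1). Let $u,\tilde u$ satisfy Definition \ref{def} with the same $u_0$, where \eqref{pointwise} is only required up to a stopping time $\tau$. Then $u(t)=\tilde u(t)$ a.s.\ on $\{t\le\tau\}$.
\end{lemma}

\begin{proof}
By (i) and localization we may assume that $u$ and $\tilde u$ are uniformly bounded before $\tau$. For almost every $x$, the semimartingale $X=u(\cdot,x)-\tilde u(\cdot,x)$ satisfies $d\langle X\rangle\le C|X|^{2\gamma}dt$. Since $2\gamma>1$, its local time at zero vanishes, and Tanaka's formula gives $d|X|=\sgn(X)dX$.

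The function $f=u^{[m]}-\tilde u^{[m]}$ has the same sign as $X$. It belongs to $W^{2,1}$, so Kato's inequality gives $\int\sgn(f)\Delta f\le0$. By the stochastic Fubini theorem, the process $\|u-\tilde u\|_1$ is dominated on $[t_0,\tau]$ by a martingale with the same value at $t_0$. Hence
\[
 \E\big[\one_{t\le\tau}\big(1\wedge\|u(t)-\tilde u(t)\|_1\big)\big]\le\E\big[1\wedge\|u(t_0)-\tilde u(t_0)\|_1\big],
\]
and the right hand side tends to zero as $t_0\to0$.
\end{proof}

The following bound is of the kind proved in \cite{DG19}. We include a short proof.

\begin{lemma}\label{lem:sup}
If $|\sigma_n|\le C_0(1+|r|)$, then $\E\|u_n\|_{L^\infty(Q)}\le C(d,m,T,C_0,\|u_0\|_\infty)$. In particular the bound does not depend on $M$.
\end{lemma}

\begin{proof}
It\^o's formula and Gronwall's lemma bound $\sup_t\E\|u_n(t)\|_p^p$ for every $p\ge2$, independently of $M$. Let $d\zeta=\Delta\zeta\,dt+\sigma_n(t,x,u_n)dW$ with $\zeta(0)=0$. For $p>d+2$, the $L^p$ theory of \cite{Kr99} gives
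\[
 \E\|\zeta\|_{L^\infty(Q)}^p+\E\|\nabla\zeta\|_{L^p(Q)}^p\le C\,\E\|\sigma_n(u_n)\|_{L^p(Q)}^p\le C .
\]
With $a=\partial_r\phi_n(t,u_n)\le C(1+|u_n|)^{m-1}$, the function $y=u_n-\zeta$ solves $\partial_ty=\dv(a\nabla y+f)$. Here $f=(a-1)\nabla\zeta$ is bounded in $L^p(\Omega\times Q)$ for every $p<\infty$.

Let $k\ge k_0:=1+\|u_{0,n}\|_\infty+\|\zeta\|_{L^\infty(Q)}$. Then $a\ge1$ on $\{y>k\}$, and testing with $(y-k)_+$ gives
\[
 \sup_t\|(y-k)_+\|_2^2+\int_Q|\nabla(y-k)_+|^2\le2\|f\|_{L^p(Q)}^2\,|\{y>k\}|^{1-2/p}.
\]
For $p>d+2$, De Giorgi's iteration \cite[Section II.6]{LSU68} yields $y\le k_0+C\|f\|_{L^p(Q)}$. The same argument applies to $-y$.
\end{proof}

Suppose now that both theorems have been proved under (A3). Let $\chi$ be a smooth cut-off with $\chi=1$ on $[-1,1]$. For integers $R\ge\|u_0\|_\infty$, let $u^R$ be the solution for the coefficient $\sigma(x,r)\chi(r/R)$. Lemma \ref{lem:sup} applies with $C_0$ independent of $R$. So the event $\Omega_R=\{\|u^R\|_{L^\infty(Q)}\le R\}$ has probability at least $1-C/R$.

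Let $R'\ge R$. Up to the stopping time $\inf\{t:\|u^R\|_{L^\infty((0,t)\times\T)}>R\}$, the process $u^R$ solves the equation of $u^{R'}$. By Lemma \ref{lem:unique}, $u^{R'}=u^R$ on $\Omega_R$. By locality of the stochastic integral, $u=\lim_Ru^R$ is a pointwise strong solution of \eqref{spme}. It inherits all almost sure properties of the $u^R$, and it is unique by Lemma \ref{lem:unique}. It therefore remains to prove existence and the estimates under (A3).

\section{Proof of Theorem \ref{thm:signed}}\label{sec:signed}

We are in Case I. Until Section \ref{sec:limit} we drop the index $n$ and write
\[
 v=\phi(t,u),\qquad a=\partial_r\phi(t,u),\qquad w=\Delta v,\qquad \rho=\rho(t,u).
\]
Thus $\nabla v=a\nabla u$ and $a\rho=mv$. We have $a\le C$, $|v|\le C|u|\le C$ and $t\le s\le T+1$. From \eqref{reg},
\begin{equation}\label{scaling}
 s\,\partial_t\phi=\frac{r\partial_r\phi-m\phi}{m-1},
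\end{equation}
and
\begin{equation}\label{rho}
\begin{gathered}
 C^{-1}|r|\le|\rho|\le C|r|,\qquad |\partial_r\rho|+|r\partial_r^2\rho|\le C,\\
 |s\,\partial_t\rho|\le C|r|,\qquad |r\partial_r^2\phi|\le C\partial_r\phi .
\end{gathered}
\end{equation}

\subsection{Preliminary estimates}

It\^o's formula gives
\begin{equation}\label{eq:v}
 dv=(aw+\partial_t\phi+K)\,dt+F\,dW,\qquad F=m\,v\,g,\qquad K=v\,k\,|g|^2 .
\end{equation}
Here $k=\frac{m^2}2\phi\,\partial_r^2\phi/(\partial_r\phi)^2$ is a fixed smooth function of $r/\eps$, which is constant for $|r|\ge\eps$.

For a smooth function $\Gamma(t,x,r)$ put $\Gamma^*=\Gamma+\rho\,\partial_r\Gamma/m$. Evaluating at $r=u$, the chain rule gives
\begin{align*}
 \nabla(v\Gamma)&=\Gamma^*\nabla v+v\nabla_x\Gamma,\\
 \Delta(v\Gamma)&=\Gamma^*w+\partial_r\Gamma^*\,a|\nabla u|^2+2\nabla_x\Gamma^*\cdot\nabla v+v\Delta_x\Gamma .
\end{align*}
For $\Gamma=mg$ all coefficients in these formulas are bounded. For $\Gamma=k|g|^2$ the same is true, except that $|\partial_r\Gamma^*|\le C+C\eps^{-1}\one_{|r|\le\eps}$. Therefore
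\begin{equation}\label{FK}
\begin{aligned}
 |\nabla F|+|\nabla K|&\le C(|\nabla v|+|v|),\\
 |\Delta F|&\le C\big(|w|+a|\nabla u|^2+|\nabla u|+|u|\big),\\
 |\Delta K|&\le C\big(|w|+(1+\eps^{-1}\one_{|u|\le\eps})\,a|\nabla u|^2+1\big).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:energy}
We have $\displaystyle\ \E\int_Q\big(1+\eps^{-1}\one_{|u|\le\eps}\big)a|\nabla u|^2+\E\int_Qs\,a\,w^2\le C$.
\end{lemma}

\begin{proof}
Apply It\^o's formula to $\int\eta(t,u)$ with $\eta=r^2+\sqrt{r^2+\eps(t)^2}$. We have $\partial_t\eta\le0$, $\partial_r^2\eta\,|\sigma|^2\le C$ and $\partial_r^2\eta\ge c(1+\eps^{-1}\one_{|r|\le\eps})$. This bounds the first term.

Next, \eqref{scaling} and \eqref{rho} give $|\nabla(s\,\partial_t\phi(t,u))|\le C|\nabla v|$. By \eqref{eq:v} and \eqref{FK},
\[
 d\Big(\frac s2\|\nabla v\|_2^2\Big)+s\int aw^2\,dt\le C\big(\|\nabla v\|_2^2+1\big)dt+d(\text{local martingale}).
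\]
Since $|\nabla v|^2\le Ca|\nabla u|^2$, the second bound follows from the first and \eqref{tn}.
\end{proof}

For a vector field $Z$ we write $\hat Z=Z/|Z|$ on $\{Z\ne0\}$. We set $|Z||\nabla\hat Z|^2=0$ on $\{Z=0\}$.

\begin{lemma}\label{lem:kato}
Let $Z$ be an $\R^N$-valued field, smooth in $x$, with deterministic initial value and
\[
 dZ=(\Delta(aZ)+f)\,dt+G\,dW,\qquad |G|^2\le H|Z|,\quad H\ge0.
\]
Let $\tau\le T$ be a stopping time before which $f$, $G$ and the $C^2$ norms of $a$ and $Z$ are bounded. Then
\[
 \E\|Z(\tau)\|_1+\E\int_0^\tau\!\!\int a|Z||\nabla\hat Z|^2\le\|Z(0)\|_1+\E\int_0^\tau\!\!\int\Big(|f|+\frac H2\Big).
\]
\end{lemma}

\begin{proof}
Apply It\^o's formula to $\int L$, where $L=(|Z|^2+\lambda^2)^{1/2}$. The correction term is at most $|G|^2/(2L)\le H/2$. Moreover
\[
 \int\frac ZL\cdot\Delta(aZ)=-\int a\sum_i\Big(\frac{|\partial_iZ|^2}L-\frac{(Z\cdot\partial_iZ)^2}{L^3}\Big)
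 -\int\frac{\lambda^2}{L^3}\sum_i(Z\cdot\partial_iZ)\,\partial_ia .
\]
As $\lambda\to0$, the last integrand tends to zero boundedly. The first sum is nonnegative and tends to $|Z||\nabla\hat Z|^2$ on $\{Z\neq0\}$. Fatou's lemma concludes the proof.
\end{proof}

Define
\[
 Y=(\nabla u,\ \sqrt s\,\rho),\qquad V=aY=(\nabla v,\ m\sqrt s\,v),\qquad
 \mathcal D=\int a|Y||\nabla\hat Y|^2=\int|V||\nabla\hat V|^2 .
\]
The next lemma is deterministic and holds at each fixed time.

\begin{lemma}\label{lem:hessian}
Almost everywhere $|D^2v|\le|w|+C|V||\nabla\hat V|$. Moreover,
\begin{equation}\label{cubic}
 \mathcal I:=\int a^2|\nabla u|^3\le C\Big(\mathcal D+\int aw^2+\int a|\nabla u|^2+1\Big).
\end{equation}
\end{lemma}

\begin{proof}
On $\{V=0\}$ we have $\nabla v=0$, so $D^2v=0$ almost everywhere there. On $\{V\ne0\}$ write $\nabla v=|V|\mathbf n$, where $\mathbf n$ consists of the first $d$ components of $\hat V$. With $\xi=\nabla|V|$,
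\[
 D^2v=\mathbf n\otimes\xi+\mathcal R,\qquad|\mathcal R|\le|V||\nabla\hat V| .
\]
Taking the trace gives $|\mathbf n\cdot\xi|\le|w|+\sqrt d\,|\mathcal R|$. Symmetry of $D^2v$ gives $|\mathbf n\otimes\xi-\xi\otimes\mathbf n|\le2|\mathcal R|$. The first claim follows from the identity
\[
 |\mathbf n\otimes\xi|^2=(\mathbf n\cdot\xi)^2+\tfrac12|\mathbf n\otimes\xi-\xi\otimes\mathbf n|^2 .
\]

For the second claim, integrate by parts and use $|u|\le M$:
\[
 \mathcal I=\int|\nabla v|\nabla v\cdot\nabla u=-\int u\,\dv(|\nabla v|\nabla v)\le C\int|\nabla v||D^2v| .
\]
By the first claim and the Cauchy--Schwarz inequality,
\[
 \mathcal I\le C\Big(\int aw^2\Big)^{1/2}\Big(\int a|\nabla u|^2\Big)^{1/2}+C\,\mathcal D^{1/2}\Big(\int|\nabla v|^2|V|\Big)^{1/2}.
\]
Finally $|\nabla v|^2|V|\le C(|\nabla v|^3+1)\le C(a^2|\nabla u|^3+1)$. Young's inequality gives \eqref{cubic}.
\end{proof}

\subsection{The B\'enilan--Crandall estimate}

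\begin{proposition}\label{prop:BC}
Uniformly in $n$,
\[
 \sup_{t\le T}\E\big(t\|w\|_1+\|\nabla u\|_1\big)+\E\int_0^Tt\|D^2v\|_1\,dt\le C\big(1+|u_0|_{BV}\big).
\]
\end{proposition}

\begin{proof}
Let $z=sw+u/(m-1)$ and $Z=(z,Y)$. We compute the equation for each component of $Z$.

Since $\nabla w=\Delta(a\nabla u)$,
\[
 d\nabla u=\Delta(a\nabla u)\,dt+\nabla(\rho g)\,dW,\qquad|\nabla(\rho g)|\le C(|\nabla u|+|u|).
\]
For $y=\sqrt s\,\rho$ we have $\Delta(ay)=m\sqrt s\,w$. Hence $dy=(\Delta(ay)+f_y)\,dt+y\,\partial_r\rho\,g\,dW$, with
\[
 f_y=\frac\rho{2\sqrt s}+\sqrt s\Big(\partial_t\rho+(\partial_r\rho-m)w+\frac12\partial_r^2\rho\,\rho^2|g|^2\Big).
\]
By \eqref{rho} and $s|w|\le|z|+C$, we get $|f_y|\le Cs^{-1/2}(1+|z|)$. Also $u^2\le Cs^{-1/2}|y|$. So the noise coefficient $G_Y$ of $Y$ satisfies
\begin{equation}\label{GY}
 |G_Y|^2\le C|Y|\big(|Y|+s^{-1/2}\big).
\end{equation}

By \eqref{eq:v} and \eqref{scaling}, the drift of $z$ is
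\[
 w+\Delta(s\,aw)+\frac{\Delta(au)-mw}{m-1}+s\Delta K+\frac w{m-1}=\Delta(az)+s\Delta K .
\]
The multiples of $w$ cancel exactly. This is the purpose of the time dependence in \eqref{reg}. The noise coefficient of $z$ is $G_z=s\Delta F+\rho g/(m-1)$. By \eqref{FK},
\begin{align*}
 |s\Delta K|&\le C\big(|z|+1+(1+\eps^{-1}\one_{|u|\le\eps})a|\nabla u|^2\big),\\
 |G_z|&\le C\big(|Z|+|u|+s\,a|\nabla u|^2\big).
\end{align*}
Since $|\nabla u|\le|Z|$, this and \eqref{GY} give
\begin{equation}\label{GZ}
 |G_z|^2+|G_Y|^2\le C|Z|\big(|Z|+s^{-1/2}+s^2a^2|\nabla u|^3\big).
\end{equation}

Let $\tau$ be the first time at which $\|u\|_{C^5}$ exceeds a given large number, capped at $T$. Put $B=1+|u_0|_{BV}$ and $\mathcal N(t)=\E\|Z(t\wedge\tau)\|_1<\infty$. By \eqref{tn}, $\|Z(0)\|_1\le CB$. Lemma \ref{lem:kato} for $Y$, with \eqref{GY}, gives
\begin{equation}\label{Dbound}
 \E\int_0^{t\wedge\tau}\mathcal D\le CB+C\int_0^t\frac{\mathcal N(t')}{\sqrt{t'}}\,dt' .
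\end{equation}
Lemma \ref{lem:kato} for $Z$, with \eqref{GZ} and Lemma \ref{lem:energy}, gives
\[
 \mathcal N(t)\le CB+C\int_0^t\frac{\mathcal N(t')}{\sqrt{t'}}\,dt'+C\,\E\int_0^{t\wedge\tau}s^2\mathcal I .
\]
By \eqref{cubic} and Lemma \ref{lem:energy}, the last term is at most $C+C\,\E\int_0^{t\wedge\tau}\mathcal D$. Insert \eqref{Dbound} and apply Gronwall's lemma. Removing the stopping time by Fatou's lemma, we obtain
\[
 \sup_{t\le T}\E\|Z(t)\|_1+\E\int_0^T\mathcal D\le CB .
\]
This bounds $t\|w\|_1$ and $\|\nabla u\|_1$. Lemma \ref{lem:hessian} and $|V|\le C|Z|$ give
\[
 \|D^2v\|_1\le\|w\|_1+C\,\mathcal D^{1/2}\|Z\|_1^{1/2},
\]
which bounds the remaining term.
\end{proof}

\subsection{Passage to the limit}\label{sec:limit}

Now let $u$ be the limit from Lemma \ref{lem:conv} and $v=u^{[m]}$. By Proposition \ref{prop:BC}, lower semicontinuity and Fatou's lemma, $\nabla v\in BV$ for almost every $(\omega,t)$. Moreover \eqref{est:signed} holds with total variations of measures in place of $L^1$ norms. We must show that these measures have densities and that \eqref{pointwise} holds. Fix $t_0>0$.

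\emph{Step 1: $u(\cdot,x)$ is continuous.} Let $\psi(r)=r^{[m+2]}$, so that $|\psi'(u_n)|\le C\sqrt{a_n}$. By Lemma \ref{lem:energy}, a subsequence of $\psi'(u_n)w_n$ converges weakly in $L^2(\Omega\times(t_0,T)\times\T)$ to a progressively measurable field $\xi$. Passing to the limit in It\^o's formula gives, for each $t\ge t_0$ and almost every $(\omega,x)$,
\begin{equation}\label{psi}
 \psi(u(t))=\psi(u(t_0))+\int_{t_0}^t\Big(\xi+\frac12\psi''(u)|\sigma|^2\Big)dt'+\int_{t_0}^t\psi'(u)\sigma\,dW .
\end{equation}
Since $\psi$ is a homeomorphism of $\R$, this provides a version of $u$ that is continuous in $t$ for almost every $(\omega,x)$. Versions for different $t_0$ agree.

\emph{Step 2: $u(\cdot,x)$ is a semimartingale.} Put
\[
 A(t,x)=u(t,x)-u(t_0,x)-\int_{t_0}^t\sigma(x,u)\,dW .
\]
For each $t$, $A(t)$ is the limit of $\int_{t_0}^tw_n\,dt'$ in $L^1(\Omega\times\T)$. For every finite partition of $[t_0,T]$, Proposition \ref{prop:BC} therefore gives
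\[
 \E\int\sum_j|A(t_{j+1})-A(t_j)|\le CB/t_0 .
\]
By continuity and monotone convergence along dyadic partitions, the total variation of $A(\cdot,x)$ is integrable over $\Omega\times\T$.

\emph{Step 3: $A(\cdot,x)$ is absolutely continuous.} Fix $x$ outside a null set and let $X=u(\cdot,x)$. Comparing \eqref{psi} with It\^o's formula for $\psi(X)$ gives $\psi'(X)dA=\xi\,dt$. So $\one_{X\ne0}\,dA$ is absolutely continuous.

Since $d\langle X\rangle\le CX^2dt$, the left and right local times of $X$ at zero both vanish. Their difference equals $2\int\one_{X=0}\,dA$ \cite[Theorem VI.1.7]{RY99}. Thus $\one_{X=0}\,dA=0$, and $dA=\bar w\,dt$ with
\[
 \bar w=\one_{u\ne0}\,\xi/\psi'(u)\in L^1(\Omega\times(t_0,T)\times\T).
\]
On the other hand $A(t)=\int_{t_0}^t\Delta v\,dt'$ in the sense of distributions. Hence $\Delta v=\bar w$, which proves \eqref{pointwise}.

\emph{Step 4: the Hessian has a density.} For almost every $(\omega,t)$ we know that $\nabla v\in BV$ and $\Delta v\in L^1$. By Alberti's theorem \cite{A93}, the singular part of the derivative of a $BV$ map has a density of rank one with respect to its total variation. For $D^2v$ this density is symmetric and of norm one, so its trace is $\pm1$. The singular parts of $D^2v$ and $\Delta v$ therefore have the same total variation, which is zero. So $v\in W^{2,1}$.

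This proves \eqref{est:signed} and property (ii) of Definition \ref{def}. Property (i) follows from Lemma \ref{lem:conv}. \qed

\section{Proof of Theorem \ref{thm:positive}}\label{sec:positive}

We are in Case II and again drop the index $n$. Thus $0<u\le M$ and $u$ is smooth in $x$. We write
\[
 v=u^m,\qquad a=mu^{m-1},\qquad \ee=u^{m-2}|\nabla u|^2=\frac4{m^2}|\nabla u^{m/2}|^2 .
\]

\subsection{Weighted estimates}

\begin{lemma}\label{lem:weighted}
Let $0<\mu<2\gamma-1$. Let $\nu\ge0$ with $m-3<\nu<m-1$. Then
\begin{equation}\label{weighted}
 \E\int_Qu^{-\mu}\ee\le C,\qquad\quad\E\int_Qt\,u^\nu\big(|D^2v|^2+\ee^2\big)\le C .
\end{equation}
\end{lemma}

\begin{proof}
It\^o's formula for $\int u^{1-\mu}$ gives
\[
 m\mu(1-\mu)\,\E\int_Qu^{-\mu}\ee\le\E\int u(T)^{1-\mu}+\frac{\mu(1-\mu)}2\,\E\int_Qu^{-1-\mu}|\sigma|^2 .
\]
The right hand side is bounded by (A1). This proves the first estimate. In particular $\E\int_Q\ee\le C$.

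For the second estimate set
\[
 \kappa=\frac{m+1+\nu}2,\qquad P=u^\kappa,\qquad\alpha=\frac{m-1}\kappa,\qquad b=\frac{m-\kappa}\kappa .
\]
The conditions on $\nu$ say that $0<\alpha<1$ and $0<b/\alpha\le\frac12$. Write $X=\Delta P$, $Y=|\nabla P|^2/P$ and $S=D^2P(\nabla P,\nabla P)/P$. Then
\[
 dP=\Big(mP^\alpha(X+bY)+\frac{\kappa(\kappa-1)}2u^{\kappa-2}|\sigma|^2\Big)dt+\kappa u^{\kappa-1}\sigma\,dW .
\]
By (A1), and since $2\kappa-m\ge1$ and $2\gamma>1$,
\[
 |\nabla P|^2+|\nabla(u^{\kappa-1}\sigma)|^2+|\nabla P||\nabla(u^{\kappa-2}|\sigma|^2)|
 \le Cu^{2\gamma-2}\big(|\nabla P|^2+P^2\big)\le C(\ee+1).
\]
It\^o's formula for $\frac t2\|\nabla P\|_2^2$ therefore gives
\begin{equation}\label{Pest}
 d\Big(\frac t2\|\nabla P\|_2^2\Big)+m\,t\int P^\alpha(X^2+bXY)\,dt\le C\int(\ee+1)\,dt+d(\text{local martingale}).
\end{equation}

The divergences of $P^{\alpha-1}|\nabla P|^2\nabla P$ and of $P^\alpha(D^2P\nabla P-X\nabla P)$ have integral zero. This means
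\[
 \int P^\alpha\big(XY+2S+(\alpha-1)Y^2\big)=0,\qquad
 \int P^\alpha\big(|D^2P|^2-X^2+\alpha(S-XY)\big)=0 .
\]
Eliminating $S$, we find
\[
 \int P^\alpha(X^2+bXY)=\int P^\alpha\Big[\Big(1-\frac{2b}{3\alpha}\Big)X^2+\frac{2b}{3\alpha}|D^2P|^2+\frac{b(1-\alpha)}3Y^2\Big].
\]
All three coefficients are positive. By localization, \eqref{Pest} yields $\E\int_Qt\,P^\alpha(|D^2P|^2+Y^2)\le C$. Finally,
\[
 |D^2v|+\ee\le Cu^{m-\kappa}\big(|D^2P|+Y\big),\qquad u^{\nu+2(m-\kappa)}=P^\alpha . \qedhere
\]
\end{proof}

\subsection{A Calder\'on--Zygmund estimate on level sets}

In this subsection $\|\cdot\|_{(q)}$ is the norm of $L^q(\Omega\times Q)$.

\begin{lemma}\label{lem:CZ}
Let $1<q\le2$ and $0<\mu<2\gamma-1$. There are $\Lambda\in(1,2]$ and $C$ such that, for all $\delta\in(0,M]$,
\[
 \big\|t\,D^2v\,\one_{\{\delta\le u\le\Lambda\delta\}}\big\|_{(q)}\le C\big\|t\,\ee\,\one_{E_\delta}\big\|_{(q)}+C\delta^\mu,
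 \qquad E_\delta:=\{\delta/\Lambda\le u\le\Lambda^2\delta\}.
\]
\end{lemma}

\begin{proof}
We use maximal regularity for the heat equation \cite[Section IV.9]{LSU68} in the following form. If $\partial_ty=c\Delta y+h$ on $Q$ with $y(0)=0$ and a constant $c>0$, then
\begin{equation}\label{MR}
 \|cD^2y\|_{L^q(Q)}\le C_q\|h\|_{L^q(Q)} .
\end{equation}
The constant does not depend on $T$. By rescaling time, it does not depend on $c$ either. Choose $\Lambda\in(1,2]$ with $\sqrt d\,C_q(\Lambda^{2(m-1)}-1)\le\frac12$.

Let $\chi$ be smooth with $0\le\chi\le1$, with $\chi=1$ on $[1,\Lambda]$, and with support in $[\Lambda^{-1},\Lambda^2]$. Put
\[
 \theta(r)=\int_0^r\chi(r'/\delta)\,dr',\qquad U=\theta(u),\qquad c=m\delta^{m-1}.
\]
Then $0\le U\le4\delta$ and $|\theta''|\le C/\delta$. The derivatives $\theta'(u)$ and $\theta''(u)$ vanish outside $E_\delta$. We have
\[
 \theta'(u)\Delta v=a\Delta U+\big(m(m-1)\theta'(u)-m\,u\,\theta''(u)\big)\ee .
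\]
It\^o's formula and (A1) therefore give
\[
 dU=\big(c\Delta U+(a-c)\Delta U+f\big)dt+\theta'(u)\sigma\,dW,\qquad |f|\le C\big(\ee+\delta^{2\gamma-1}\big)\one_{E_\delta}.
\]
Since $\Delta U=0$ outside $E_\delta$,
\begin{equation}\label{freeze}
 |(a-c)\Delta U|\le\sqrt d\,(\Lambda^{2(m-1)}-1)\,c\,|D^2U| .
\end{equation}

Let $\zeta$ solve $d\zeta=c\Delta\zeta\,dt+t\,\theta'(u)\sigma\,dW$ with $\zeta(0)=0$. On $E_\delta$ we have $c|\nabla u|^2\le C\delta\,\ee$. It\^o's formula for $\|\nabla\zeta\|_2^2$, (A1) and \eqref{weighted} give
\begin{equation}\label{zeta}
\begin{aligned}
 \|cD^2\zeta\|_{(2)}^2&\le\frac c2\,\big\|t\nabla(\theta'(u)\sigma)\big\|_{(2)}^2
 \le Cc\,\E\int_{E_\delta}\big(\delta^{2\gamma-2}|\nabla u|^2+\delta^{2\gamma}\big)\\
 &\le C\big(\delta^{2\gamma-1+\mu}+\delta^{2\gamma}\big)\le C\delta^{2\mu}.
\end{aligned}
\end{equation}

For fixed $\omega$, the function $y=tU-\zeta$ vanishes at $t=0$ and solves
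\[
 \partial_ty=c\Delta y+t(a-c)\Delta U+tf+U .
\]
Apply \eqref{MR} and \eqref{freeze}. The norm $\|c\,tD^2U\|_{L^q(Q)}$ is finite and appears on the right with a factor at most $\frac12$, so it can be absorbed. Taking $L^q(\Omega)$ norms and using \eqref{zeta}, we obtain
\[
 \|c\,tD^2U\|_{(q)}\le C\|t\,\ee\,\one_{E_\delta}\|_{(q)}+C\delta^\mu .
\]
On $\{\delta\le u\le\Lambda\delta\}$ we have $D^2U=D^2u$, hence $|D^2v|\le C(c|D^2U|+\ee)$. The claim follows.
\end{proof}

\subsection{Conclusion}

We claim that, uniformly in $n$,
\begin{equation}\label{final}
 \|t\,D^2v\|_{(q)}+\|t\,\ee\|_{(q)}\le C .
\end{equation}
If $m<3$, this follows from \eqref{weighted} with $\nu=0$, for every $q\le2$.

Let $m\ge3$. By \eqref{range} we can choose $\mu<2\gamma-1$ and $\nu>m-3$, admissible in Lemma \ref{lem:weighted}, such that
\[
 \beta:=\frac{\mu(2-q)-\nu(q-1)}q>0 .
\]
By \eqref{weighted},
\[
 \|t\,\ee\,\one_{E_\delta}\|_{(1)}\le C\delta^\mu,\qquad\|t\,\ee\,\one_{E_\delta}\|_{(2)}\le C\delta^{-\nu/2}.
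\]
H\"older's inequality gives $\|t\,\ee\,\one_{E_\delta}\|_{(q)}\le C\delta^\beta$. Lemma \ref{lem:CZ} then gives
\[
 \big\|t\,(|D^2v|+\ee)\,\one_{\{\delta\le u\le\Lambda\delta\}}\big\|_{(q)}\le C(\delta^\beta+\delta^\mu).
\]
Summing over $\delta=M\Lambda^{-j}$, $j\ge1$, proves \eqref{final}.

Let $u\ge0$ now be the limit from Lemma \ref{lem:conv}. Since $q>1$, the bound \eqref{final} passes to the limit by weak compactness. This gives the asserted bound on the expectation of \eqref{est:positive}. Moreover $\Delta u_n^m\rightharpoonup\Delta u^m$ in $L^q(\Omega\times(t_0,T)\times\T)$ for every $t_0>0$. So \eqref{pointwise} holds for each $t\ge t_0$ and almost every $(\omega,x)$. Its right hand side defines a version of $u$ that is continuous in time, and this version satisfies Definition \ref{def}. \qed

\section{Applications}\label{sec:appl}

\subsection{Linear and H\"older continuous noise}

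The multiplicative noise treated in \cite{G12} and \cite{BDR16} has the form $\sum_k\mu_ke_k(x)\,u\,d\beta^k$. On the torus it satisfies (A1) and (A2) as soon as $\sum_k\mu_k^2\|e_k\|_{C^2}^2<\infty$. Theorem \ref{thm:signed} then gives two derivatives of $u^{[m]}$ for all bounded data of bounded variation.

For $\frac12<\gamma\le1$ and $\sum_k\|e_k\|_{C^1}^2<\infty$, the noise $\sum_ke_k(x)|u|^\gamma d\beta^k$ satisfies (A1). For all bounded nonnegative data, Theorem \ref{thm:positive} gives $u^m\in L^q(t_0,T;W^{2,q})$ with $q=2$ if $m<3$, and with
\[
 1<q<1+\frac{2\gamma-1}{m+2\gamma-4}\qquad\text{if }m\ge3 .
\]
In both examples $u(\cdot,x)$ is a continuous semimartingale for almost every $x$. The formulas of It\^o and Tanaka can thus be applied at a fixed point in space.

\subsection{Regularity of the solution itself}

Let $m\ge2$, and let $u$ and $q$ be as in Theorem \ref{thm:positive}. Since $|r-r'|^{m/2}\le|r^{m/2}-r'^{\,m/2}|$ for $r,r'\ge0$,
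\[
 \|u(\cdot+h)-u\|_{mq}^{mq}\le|h|^{2q}\,\|\nabla u^{m/2}\|_{2q}^{2q}.
\]
Hence, almost surely,
\[
 u\in L^{mq}\big(t_0,T;B^{2/m}_{mq,\infty}(\T)\big)\qquad\text{for every }t_0>0 .
\]
For bounded nonnegative data and positive times, this reaches the endpoint $2/m$ left out in \cite{BGW22} and raises the integrability from $m$ to $mq$. The estimates of \cite{G21,BGW22} allow unbounded data and hold up to $t=0$, so there is no conflict with their optimality.

\subsection{Sharpness}

\begin{proposition}\label{prop:sharp}
Let $d\ge1$, $m>2$ and $q\ge\frac{m-1}{m-2}$. Let $\sigma(x,u)dW=c\,u\,d\beta^1$ with $c\in\R$. There is a nonnegative $u_0\in L^\infty\cap BV$ such that, almost surely, $\Delta u^m(t)\notin L^q(\T)$ for almost all sufficiently small $t>0$.
\end{proposition}

\begin{proof}
Let $\mathcal B(\tau,x)$ be a Barenblatt solution \cite{V07} whose support at $\tau=1$ lies inside the open unit cube. Put $u_0=\mathcal B(1,\cdot)$, $\mathcal E_t=\exp(c\beta^1_t-c^2t/2)$ and
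\[
 u(t,x)=\mathcal E_t\,\mathcal B\Big(1+\int_0^t\mathcal E_{t'}^{m-1}dt',\ x\Big).
\]
By It\^o's formula, $u$ is a pointwise strong solution up to the positive stopping time at which its support reaches the boundary of the cube. By Lemma \ref{lem:unique}, it equals the solution of Theorem \ref{thm:positive} until then.

Inside the support and near its boundary, $\Delta\mathcal B^m=\partial_\tau\mathcal B$ is comparable to the distance to the boundary raised to the power $-\frac{m-2}{m-1}$. This function is not in $L^q$.
\end{proof}

Thus, for Lipschitz noise and $1<q\le2$, the conclusion of Theorem \ref{thm:positive} holds for all admissible data and coefficients if and only if $(m-2)q<m-1$. In particular, $m<3$ is exactly the range in which bounded nonnegative solutions are always strong in $L^2$ at positive times.

\end{document}
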